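\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{keylemma}{Key lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

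\begin{document}

\title{On non-uniqueness for convex inclusions in the planar\\ inverse conductivity problem with one measurement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a body $\Omega\subset\R^2$ whose conductivity is a known constant $k\neq1$ on an unknown convex inclusion $D$ and is $1$ elsewhere. The problem is whether the Cauchy data of one non-constant voltage potential determine $D$. We prove that the answer is no, for every $\Omega$ and every $k$. Arbitrarily close to any convex body in $\Omega$ there is a strictly convex inclusion with real analytic boundary which shares a non-trivial Cauchy pair with an ellipse of arbitrarily small diameter. The boundary voltage can be prescribed up to a polynomial. Hence the uniqueness theorem of Friedman--Isakov and the reconstruction formulae of Ikehata do not extend from convex polygons to convex domains. The phenomenon is nonlinear: we show that uniqueness holds in the problem linearized at $k=1$.

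\medskip\noindent AMS: 35R30, 35R05, 30E25

\medskip\noindent Key words: Inverse conductivity problem, one measurement, convex inclusion, non-uniqueness, parametric resonance
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and fix $k>0$, $k\ne1$. Given a domain $D$ with $\ol D\subset\Omega$ and a real $f\in H^{1/2}(\partial\Omega)$, let $u\in H^1(\Omega)$ solve
\begin{equation}\label{eq}
\nabla\cdot\{1+(k-1)\chi_D\}\nabla u=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega,
\end{equation}
and write $\Lambda_Df=\partial u/\partial\nu|_{\partial\Omega}$. One measurement is one pair $(f,\Lambda_Df)$.

Friedman--Isakov \cite{FI} showed that any measurement with non-constant $f$ determines $D$ among the convex polygons satisfying
\begin{equation}\label{far}
\diam D<\dist(D,\partial\Omega).
\end{equation}
Ikehata \cite{Ik}, whose paper is our starting point, gave formulae which compute the support function of such a polygon from the measurement. Both proofs work at the vertices. Their conclusions make sense for every convex domain, and this leads to the following question.

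\medskip\noindent{\bf Uniqueness problem}

\noindent Suppose that $k$ is given and that $D$ is only known to be convex. Do the Cauchy data of one non-constant solution of \eqref{eq} determine $D$?
\medskip

The known global answers concern special shapes. Kang--Seo \cite{KS} treated discs. Barcel\'o--Fabes--Seo \cite{BFS} removed \eqref{far} for convex polyhedra by choosing the input, and Seo \cite{S} determined non-convex polygons from two inputs. Recently Harrach \cite{H} proved that one generic current identifies all conductivities which are polynomial on the cells of a polyhedral subdivision. For general shapes in the plane there is the local uniqueness theorem of Alessandrini--Isakov--Powell \cite{AIP}, for inputs of index zero, and Alessandrini--Isakov \cite{AI} related non-uniqueness to analyticity of the boundary. See \cite{T} for a recent account. In the inverse problem of potential theory, which is the classical model for the present one, convex bodies are uniquely determined (Novikov \cite{N}, Gardiner--Sj\"odin \cite{GS}). To our knowledge the problem above has remained open, even for analytic inclusions and $k$ close to $1$.

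We answer it in the negative. Write $d_H$ for the Hausdorff distance.

\begin{theorem}\label{main}
Let $K\subset\Omega$ be a compact convex set with interior points and let $\delta>0$. There is an ellipse $E$ with $\diam E<\delta$, lying in the $\delta$-neighbourhood of $K$, which has the following property. For every real $f\in H^{1/2}(\partial\Omega)$ there exist a real polynomial $P$ and a convex domain $D$ such that $\ol D\cup\ol E\subset\Omega$ and
\begin{enumerate}
\item[(i)] $\partial D$ is real analytic with positive curvature, and $d_H(\ol D,K)<\delta$;
\item[(ii)] $f+P$ is not constant on $\partial\Omega$, and $\Lambda_D(f+P)=\Lambda_E(f+P)$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $K$ satisfies \eqref{far} and $\delta$ is small, then $D$ and $E$ both satisfy \eqref{far}. So under the hypotheses of \cite{FI,Ik}, with ``convex polygon'' replaced by ``convex domain'', no formula for the support function can exist. The ratios of the areas and of the diameters of $D$ and $E$ can be made arbitrarily large.
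\end{remark}

\begin{remark}
Since $f$ is arbitrary, no condition which only prescribes the singularities of the boundary voltage restores uniqueness. On the other hand, $P$ is produced by the proof. The theorem does not decide whether some specially chosen input, for example one of index zero, determines all convex inclusions. Nor does it decide the problem with two inputs in \cite[Section 3]{A}.
\end{remark}

The derivative of $\langle\Lambda_Df,v\rangle$ with respect to $k$ at $k=1$ is $\int_D\nabla u\cdot\nabla v\,dx$, where $u$ and $v$ are harmonic and $u=f$ on $\partial\Omega$. The following elementary fact shows that Theorem \ref{main}, although valid for $k$ arbitrarily close to $1$, has no linearized counterpart.

\begin{proposition}\label{born}
Let $D_1,D_2$ be convex domains with real analytic boundaries and closures in $\Omega$, and let $u$ be a non-constant harmonic function in $\Omega$. If $\int_{D_1}\nabla u\cdot\nabla v\,dx=\int_{D_2}\nabla u\cdot\nabla v\,dx$ for all harmonic polynomials $v$, then $D_1=D_2$.
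\end{proposition}

We identify $\R^2$ with $\C$ and use the complex form of the transmission conditions. Set
\[
\mu=\frac{1-k}{1+k},\qquad 0<|\mu|<1.
\]

\begin{definition}
A function $F$, holomorphic near the boundary of a Jordan domain $D$, is \emph{compatible} with $D$ if $(F-\mu\ol F)|_{\partial D}$ extends holomorphically into $D$.
\end{definition}

If $E$ is an ellipse and $I$ is holomorphic near $\ol E$, there is exactly one function $TI$, holomorphic on $\C\setminus E$ and vanishing at infinity, such that $I+TI$ is compatible with $E$ (see \eqref{T}). Let $\cA(U)$ be the space of square integrable holomorphic functions on $U$, regarded as a real Hilbert space. Theorem \ref{main} follows quickly from the next statement.

\begin{keylemma}
Let $K$ and $\delta$ be as above. There exist an ellipse $E$ with $\diam E<\delta$ and a convex domain $U\supset\ol E$ with $d_H(\ol U,K)<\delta$ which have the following property. Let $\cV$ be a dense real subspace of $\cA(U)$ and let $I_*\in\cA(U)$. Then there are $I\in I_*+\cV$ and a convex domain $D$ with $\ol D\subset U$, satisfying (i) of Theorem \ref{main}, such that $F=I+TI$ continues holomorphically to $U\setminus D$, is not constant, and is compatible with $D$.
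\end{keylemma}

Here is an outline of the proof. After magnification, $E$ has length about $2$ and width about $\e$. It lies in $D$, except that a part of its upper side protrudes by about $\e^4$. The sets $E\setminus D$ and $D\setminus E$ contribute to the difference of the data with opposite signs. For a potential which oscillates along the upper side with a suitable frequency $N$, the two contributions cancel to leading order. We then corrugate $\partial D$, so weakly that convexity is kept. A corrugation of frequency $N$ couples the oscillating potential with a slowly varying one. A corrugation of frequency $2N$ couples it with its complex conjugate, and allows its amplitude to grow by a factor $\e^{-5}$ and fall again. This second coupling is proportional to $\mu$, so it is absent from the linearized problem. Where the amplitude is large, a very weak corrugation is enough to act as the source of the slowly varying potential.

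In this way we obtain a solution up to an error $O(\e^\infty)$ (Proposition \ref{formal}). We then show that the derivative of the exact problem has a right inverse of norm $O(\e^{-C})$ (Lemma \ref{inverse}), which allows us to remove the error.

The formulation by a conformal map and a nonlinear Riemann--Hilbert problem is in the tradition of \cite{AIP,Ch}. The amplification is a parametric resonance, as in the construction of embedded eigenvalues by von Neumann--Wigner \cite{NW}. One step of Lemma \ref{inverse} follows the proof of Coburn's lemma on Toeplitz operators \cite{Co}.

\section{Preliminaries}

\subsection{Reduction to the key lemma}

Suppose that $F$ is compatible with a smooth domain $D$, and let $g$ be the extension of $F-\mu\ol F$. On $\partial D$ we have $\Re g=(1-\mu)\Re F$ and $\Im g=(1+\mu)\Im F$. Since $k=(1-\mu)/(1+\mu)$, the Cauchy--Riemann equations show that
\begin{equation}\label{pot}
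u=\Re F\ \text{ outside }D,\qquad u=\frac{\Re g}{1-\mu}\ \text{ in }D
\end{equation}
solves the differential equation in \eqref{eq} wherever it is defined.

We may assume $\delta<\dist(K,\partial\Omega)$. Take $E$ and $U$ from the key lemma, so that $\ol U\subset\Omega$. Let $u_f$ solve \eqref{eq} with the inclusion $E$. Then $\Delta u_f$ is a measure on $\partial E$ of total mass zero. Subtracting its logarithmic potential from $u_f$ leaves a harmonic function in $\Omega$, as in \cite{KS}. On $U$ write this function as $\Re I_f$, with $\Im I_f=0$ at a fixed point. The map $f\mapsto I_f$ is bounded and linear from $H^{1/2}(\partial\Omega)$ to $\cA(U)$.

The difference between $u_f$ and the potential \eqref{pot} made from $I_f+TI_f$ and $E$ extends to a solution in the whole plane which tends to $0$ at infinity. It vanishes by the maximum principle. Hence $u_f=\Re(I_f+TI_f)$ in $U\setminus E$. Conversely, a complex polynomial $I$ equals $I_f$ up to an imaginary constant when $f=\Re(I+TI)|_{\partial\Omega}$. Complex polynomials are dense in $\cA(U)$ since $U$ is convex, and real polynomials are dense in $H^{1/2}(\partial\Omega)$. Therefore
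\[
\cV=\{I_P+ic\mid P\text{ a real polynomial},\ c\in\R\}
\]
is dense in $\cA(U)$.

The key lemma with $I_*=I_f$ gives $I=I_{f+P}+ic$ and $D$. The potential \eqref{pot} made from $F=I+TI$ and $D$ agrees with $u_{f+P}$ in $U\setminus(D\cup E)$. Extending it by $u_{f+P}$, we obtain a non-constant solution in $\Omega$ for the inclusion $D$ which equals $u_{f+P}$ near $\partial\Omega$. This proves Theorem \ref{main}.

\subsection{The ellipse and the reference domain}

Choose a $C^\infty$ convex domain $D_*$ with $d_H(\ol{D_*},K)<\delta/2$ whose boundary contains a segment of length less than $\delta$ and has positive curvature off this segment. The key lemma is invariant under similarities, with $\delta$ rescaled. So we assume that the segment is $[-3,3]$ and that $D_*\subset\{\Im z<0\}$. Fix $z_*\in D_*$.

From now on $\e>0$ is small, and $c,C$ denote positive constants independent of $\e$. Put
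\[
r(n)=\frac{1-e^{-2n\e}}{1-\mu^2e^{-2n\e}},\qquad N=\Big\lfloor\frac{3}{2\e}\log\frac1\e\Big\rfloor .
\]
Define $\tau>0$ and the functions $m,p$ by
\[
e^{2N\tau}r(N)=1,\qquad m(n)=e^{2n\tau}r(n),\qquad p(n)=1-m(n).
\]
Thus $p(N)=0$. Both $1-r(N)$ and $2N\tau$ equal $(1-\mu^2)\e^3(1+o(1))$, so $\tau=o(\e^4)$. The map
\[
z(s)=\sin(s+iw),\qquad w=\e/2-\tau,
\]
takes the half cylinder $\{\Im s>-w\}/2\pi\mathbb Z$ conformally onto $\C\setminus[-1,1]$. Let $E_t$ be the open ellipse bounded by the image of $\Im s=t$. Our ellipse is
\[
E=E_\tau .
\]

Next we bend the segment of $\partial D_*$ along $\partial E_0$. Take an even smooth function $v$ on $\R$ with $v''<0$, $v(\xi)=\sqrt{1-\xi^2}$ for $|\xi|\le1/2$, $v(\xi)\ge\sqrt{1-\xi^2}$ for $|\xi|\le1$, and $v(1)>0$. Near $[-3,3]$ the curve $\partial D_*$ is the graph of a function of $\xi=\Re z$. Add to this function $\sinh w\cdot v(\xi/\cosh w)$, multiplied by a fixed cutoff with values in $[0,1]$ which equals $1$ near $[-3,3]$. We obtain a curve $\Gamma$, bounding a domain $G$, with the following properties:
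\begin{equation}\label{geom}
\begin{gathered}
\Gamma\to\partial D_*\text{ in }C^\infty\text{ as }\e\to0,\qquad\text{the curvature of $\Gamma$ is at least }c\e,\\
E_0\subset G\subset\{\Im z<\e\},\qquad |1-z^2|\ge c\e\text{ on }\Gamma,\qquad z([-\pi/6,\pi/6])\subset\Gamma .
\end{gathered}
\end{equation}
Parametrize $\Gamma$ by $\gamma:\R/2\pi\mathbb Z\to\Gamma$, with $\gamma$ bounded in $C^\infty$, $|\gamma'|\ge c$, and $\gamma(x)=z(x)$ for $|x|\le1/2$. Let $U$ be the $\e^2$-neighbourhood of $G$ and put $\cA=\cA(U)$. Note that $E\subset E_{\e^2/2}\subset U$ and $\dist(E_{\e^2/2},\partial U)\ge c\e^2$.

We recall the classical computation of $T$. Since $z(s)=z(\pi-s-2iw)$, every $I\in\cA$ has an expansion
\begin{equation}\label{I}
I(z(s))=a_0+\sum_{n\ge1}a_n\big(e^{-ins}+(-1)^ne^{-2nw}e^{ins}\big),\qquad |a_n|\le C\e^{-2}e^{-n\e^2/2}\|I\|_{\cA}.
\end{equation}
The bound comes from the line $\Im s=\e^2/2$. Put $q_n=(-1)^ne^{-n\e}$. On $\partial E$, where $s=x+i\tau$, a function extends holomorphically into $E$ exactly when, for each $n\ge1$, its coefficient of $e^{inx}$ is $q_n$ times its coefficient of $e^{-inx}$. If $TI=\sum_{n\ge1}b_ne^{inx}$ on $\partial E$, compatibility therefore means
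\[
b_n+\mu q_n\ol{b_n}=\mu(1-q_n^2)e^{n\tau}\ol{a_n}.
\]
Solving this equation gives
\begin{equation}\label{T}
TI(z(s))=\mu\sum_{n\ge1}m(n)(\ol{a_n}-\mu q_na_n)e^{ins}.
\end{equation}
Thus $F=I+TI$ is holomorphic in $U\setminus\ol{E_{-\e^2/4}}$. Since $|ds/dz|=|1-z^2|^{-1/2}\le C\e^{-1/2}$ near $\Gamma$, this set contains the $\e^3$-neighbourhood of $\Gamma$. By \eqref{I} and \eqref{T},
\begin{equation}\label{nbhd}
|I|+|TI|\le C\e^{-4}\|I\|_{\cA}\quad\text{in the $\e^3$-neighbourhood of }\Gamma .
\end{equation}
The letter $F$ always stands for $I+TI$.

\subsection{Notation}

Functions on $\Gamma$ are regarded as $2\pi$-periodic functions of $x$, and $\partial=d/dx$. Complex derivatives are written $F_z$ or $F^{(j)}$. We write $f=\sum\hat f(n)e^{-inx}$, call the support of $\hat f$ the \emph{spectrum} of $f$, and put
\[
M[f]=\sum M(n)\hat f(n)e^{-inx}.
\]
Fix smooth periodic functions $\omega,\chi,\alpha,\chi_1$ with values in $[0,1]$ as follows, for $|x|\le\pi$:
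\[
\begin{array}{l|cccc}
&\omega&\chi&\alpha&\chi_1\\\hline
\text{equal to $1$ for $|x|\le$}&0.05&0.15&0.2&0.3\\
\text{equal to $0$ for $|x|\ge$}&0.1&0.2&0.3&0.4
\end{array}
\]
Put $S=[-0.4,0.4]$ and $\rho(x)=\e^{-5\omega(x)}$.

All objects below are families indexed by $\e$. We write $f\lesssim g$ if $f\le C_\eta\e^{-\eta}g$ for every $\eta>0$. Thus logarithms are ignored; for example $N\lesssim\e^{-1}$ and $|\partial^j\rho^{\pm1}|\lesssim\rho^{\pm1}$. Constants may depend on the number of derivatives. Set
\[
\ell(z)=\e^{1/2}(\e+|1-z^2|)^{1/2}.
\]
On $\ol G$ this function is uniformly Lipschitz and $\e\le\ell\le C\e^{1/2}$. For a weight $B=\e^b$ or $B=\e^b\rho$, and a function $f$ on $\Gamma$, define
\[
f\in\cO(B)\iff|\partial^jf|\lesssim B\e^{-j}\text{ for all }j,\qquad
f\in\cS(B)\iff|\partial^jf|\lesssim B\ell^{-j}\text{ for all }j .
\]
So $\cS(B)\subset\cO(B)$. A quantity is \emph{moderate} if it is $O(\e^{-C})$ for some $C$. A function is \emph{negligible} if it and all its derivatives are $O(\e^\infty)$, and $f\equiv g$ means that $f-g$ is negligible. We say that $f$ is \emph{concentrated in $S$} if it is negligible outside every fixed neighbourhood of $S$.

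We use asymptotic summation in the usual way. Suppose that $y_{n+1}-y_n$ belongs to one of our classes with exponent $b+n/4$. If $n(\e)\to\infty$ slowly enough, then $y=y_{n(\e)}$ has the property that, for every $n$, $y-y_n$ belongs to the class with exponent $b+n/4$.

In Section 4 the families also depend smoothly on a parameter $\lambda\in[1,2]$. All hypotheses and conclusions about classes are then understood uniformly in $\lambda$, and for all $\lambda$-derivatives as well. This causes no change in the proofs: we use only real linear operations independent of $\lambda$, products, Taylor expansions, and asymptotic sums with $n(\e)$ independent of $\lambda$.

\subsection{Two lemmas}

Call $M\in C^\infty(\R)$ a \emph{symbol} if it is supported in $|n|\le4\e^{-3/2}$ and $|M^{(j)}(n)|\lesssim(\e^{-1/2}+|n|)^{-j}$ for all $j$. Note that if $f\in\cO(B)$, then the part of its Fourier series with $|n|\ge\e^{-1-\eta}$ is negligible for every $\eta>0$.

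\begin{lemma}\label{mult}
If $M$ is a symbol and $f\in\cO(B)$, then $M[f]\in\cO(B)$. If $f$ is also concentrated in $S$, so is $M[f]$.
\end{lemma}

\begin{proof}
Split $M$ dyadically into $O(\log(1/\e))$ pieces of scales $t\ge\e^{-1/2}$. The kernel of such a piece is $\lesssim t(1+t|x|)^{-j}$ for every $j$. So the kernel of $M$ has $L^1$ norm $\lesssim1$ and is negligible for $\e^{1/4}\le|x|\le\pi$. It remains to note that $\rho(x')\le C\rho(x)$ for $|x-x'|\le\e^{1/4}$.
\end{proof}

A smooth function $f$ on $\Gamma$ has a unique decomposition $f=\Pi f+\ol{\Pi'f}$, where $\Pi f$ and $\Pi'f$ are holomorphic in $G$ and $\Pi f(z_*)=0$.

\begin{lemma}\label{proj}
(i) The maps $\Pi$ and $\Pi'$ preserve $\cO(1)$, $\cS(1)$, boundedness in $C^\infty$, and the property $\partial f\in\cO(1)$.

(ii) If $f\in\cO(1)$ extends holomorphically into $G$, there is a holomorphic function $\tilde f$ in $U$ such that $\sup_U|\tilde f|\lesssim1$ and $\tilde f\equiv f$ on $\Gamma$.
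\end{lemma}

\begin{proof}
(i) By \eqref{geom}, a Riemann map of $(G,z_*)$ and its inverse are bounded in $C^\infty$. So it suffices to consider the Hilbert transform on the circle, which commutes with differentiation and preserves boundedness in $C^\infty$.

Let $f\in\cS(1)$, fix a point, and let $\ell_0$ be the value of $\ell$ there. Split $f$ by a cutoff to an arc of length $c\ell_0$ about this point, on which $\ell$ is comparable to $\ell_0$. The near part has $(j+1)$-th derivative $\lesssim\ell_0^{-j-1}$, so the $j$-th derivative of its transform at the point is $\lesssim\ell_0^{-j}$. For the far part we differentiate the kernel and get a bound $\lesssim\int_{c\ell_0}^{\pi}t^{-j-1}dt\lesssim\ell_0^{-j}$. For $\cO(1)$ replace $\ell$ by $\e$.

(ii) By the maximum principle $|f^{(j)}|\lesssim\e^{-j}$ in $G$. With a suitable $C$, the homothety $\phi(z)=z_*+(1-C\e^2)(z-z_*)$ maps $U$ into $G$. The $j$-th term of the series
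\[
\sum_{j\ge0} f^{(j)}(\phi(z))\,(z-\phi(z))^j/j!
\]
is holomorphic and $\lesssim\e^j$ in $U$, and belongs to $\cO(\e^j)$ on $\Gamma$. By Taylor's formula the sum of the first $n$ terms differs from $f$ on $\Gamma$ by $\cO(\e^n)$. Take an asymptotic sum.
\end{proof}

\section{Slowly varying and oscillating solutions}

For $I,\psi\in\cA$ define, near $\Gamma$,
\[
R(I,\psi)=I+TI-\mu^{-1}\ol{TI}-\ol\psi .
\]
This is real linear in $(I,\psi)$, and
\begin{equation}\label{RF}
F-\mu^{-1}\ol F=R(I,\psi)+\ol{\psi-\mu^{-1}I}.
\end{equation}
So if $R(I,\psi)$ vanishes on the boundary of a domain close to $G$, then $F$ is compatible with that domain. In this section we compute $R$ on $\Gamma$ for two kinds of functions.

\begin{proposition}\label{low}
For $f\in\cS(1)$ there are holomorphic functions $I,\psi$ in $U$ such that
\[
\sup_U(|I|+|\psi|)\lesssim1,\qquad I,\,TI,\,\psi\in\cS(1),\qquad R(I,\psi)\equiv f .
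\]
If $f$ is bounded in $C^\infty$, then also $\partial F-\partial\Pi f\in\cO(\e^{1/4})$.
\end{proposition}

\begin{proof}
First let $I$ be moderate in $U$ and belong to $\cS(1)$ on $\Gamma$. We claim that
\begin{equation}\label{gain}
TI\in\cS(\e^{1/4}).
\end{equation}
On $\ol G$ the function $\ell^2$ is comparable to $\e|(z-2i\e)^2-1|$. The maximum principle, applied to $(I^{(j)})^2((z-2i\e)^2-1)^j$, gives $|I^{(j)}|\lesssim\ell^{-j}$ on $\ol G$.

On $\partial E_0$ we have $|z'(x)|=|1-z^2|^{1/2}\le\e^{-1/2}\ell$. The $j$-th derivative of $I(z(x))$ is a sum of terms $I^{(i)}\cdot(z')^l$ with bounded coefficients, where $l\le i$ and $l+2(i-l)\le j$. Each term is $\lesssim\e^{-l/2}\ell^{-(i-l)}\le\e^{-j/2}$. By Parseval's identity and the Cauchy--Schwarz inequality, splitting the sum at $n=\e^{-1/2}$, the coefficients in \eqref{I} satisfy
\[
\sum_{n\ge1}n^j|a_n|\lesssim\e^{-j/2-1/4}.
\]
In \eqref{T} the terms with $n>\e^{-3}$ are negligible for $\Im s\ge0$, by \eqref{I}. For the other terms $m(n)\le Cn\e$. Hence $|\partial_s^jTI|\lesssim\e^{1/4-j/2}$ for $\Im s\ge0$.

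On $\Gamma$ put $\varrho=|1-z^2|\ge c\e$. Since $|d^is/dz^i|\le C\varrho^{1/2-i}$, we obtain for $j\ge1$
\[
|(TI)^{(j)}|\lesssim\sum_{i=1}^j\e^{1/4-i/2}\varrho^{i/2-j}\le C\e^{1/4}(\e\varrho)^{-j/2}.
\]
This proves \eqref{gain}. If $I$ is bounded in $C^\infty(\Gamma)$, the same argument gives $|\partial_s^jTI|\le C\e$, and $|(TI)^{(j)}|\le C\e\varrho^{1/2-j}$ for $j\ge1$. In that case
\begin{equation}\label{gain2}
TI\in\cS(\e),\qquad\partial TI\in\cO(\e^{1/2}).
\end{equation}

Now set $f_0=f$ and, using Lemma \ref{proj},
\[
I_n=\widetilde{\Pi f_n},\qquad\psi_n=-\widetilde{\Pi'f_n},\qquad f_{n+1}=f_n-R(I_n,\psi_n)\equiv\mu^{-1}\ol{TI_n}-TI_n .
\]
By \eqref{gain}, $f_n\in\cS(\e^{n/4})$. An asymptotic sum of $\sum(I_n,\psi_n)$ is the required pair.

If $f$ is bounded in $C^\infty$, then \eqref{gain2} and Lemma \ref{proj} give $I_1\in\cS(\e)$ and $\partial TI_0,\,\partial I_1\in\cO(\e^{1/2})$. The remainder $F-I_0-TI_0-I_1$ lies in $\cS(\e^{5/4})$, so its derivative lies in $\cO(\e^{1/4})$.
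\end{proof}

Call $a$ a \emph{wave} if it belongs to some class $\cO(\e^b)$, is concentrated in $S$, and has spectrum in $[\frac12\e^{-1/2},2\e^{-3/2}]$. On this interval $m$ agrees with a symbol.

\begin{proposition}\label{high}
For every wave $a\in\cO(\e^b)$ there is a holomorphic function $\cH a$ in $U$ such that $\sup_U|\cH a|\lesssim\e^b$ and, on $\Gamma$,
\[
\cH a\equiv a,\qquad T\cH a\equiv\mu\,\ol{m[a]}.
\]
Consequently
\begin{equation}\label{disp}
R\big(\cH a,\cH(\mu\,m[a])\big)\equiv p[a].
\end{equation}
\end{proposition}

\begin{proof}
Extend $a$ by $a(s)=\sum\hat a(n)e^{-ins}$. On the spectrum of $a$ the function $e^{tn}$ agrees with a symbol, uniformly for $t\le2\e^2$, and it is exponentially small for $t\le-c$. By Lemma \ref{mult}, $|a(s)|\lesssim\e^b$ in the half cylinder $\Im s\le2\e^2$, and $a(s)$ is negligible there outside every fixed complex neighbourhood of $S$.

Use $z(s)$ as a chart on a fixed rectangle $|\Re s|<1/2$, $|\Im s|<c$. This chart passes through the segment $[-1,1]$, and in it $U$ lies in $\Im s\le2\e^2$. Let $\phi$ be a fixed cutoff in the chart, equal to $1$ near $S$, and put
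\[
\cH a=\phi a-\frac1\pi\int_U\frac{(a\,\phi_{\bar z})(\zeta)}{z-\zeta}\,dA(\zeta).
\]
This function is holomorphic in $U$. The density $a\,\phi_{\bar z}$ is negligible in $U$. So the integral is $O(\e^\infty)$ in $U$, and by interior estimates it is negligible on $\ol G$. Thus $\cH a\equiv a$ on $\Gamma$.

A point $z(x)$ on the lower side of $\partial E_0$ has chart coordinate $\pi-x-2iw$. Hence $\cH a(z(x))\equiv a(x)+a(\pi-x-2iw)$ for all real $x$. So the coefficients \eqref{I} of $\cH a$ differ from $\hat a(n)$ by the Fourier coefficients of a negligible function. In \eqref{T} we have $m(n)\le2$ for $n\le\e^{-3}$, and the remaining terms are negligible as before. Therefore, for $\Im s\ge0$,
\[
T\cH a\,(z(s))\equiv\mu\,\ol{m[a](\bar s)}-\mu^2\,(e^{-n\e}m)[a](\pi-s).
\]
The first term is negligible away from $S$, and near $S$ the curve $\Gamma$ is given by $\Im s=0$. The second is negligible away from $\pi-S$. A small fixed neighbourhood of $\pi-S$ in $\Im s\ge0$ corresponds to points of $G$ just below $E_0$, so it does not meet $\Gamma$. This proves the formula for $T\cH a$. Finally, the left side of \eqref{disp} is $\equiv a+\mu\ol{m[a]}-m[a]-\mu\ol{m[a]}=p[a]$.
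\end{proof}

\begin{lemma}\label{symb}
On the set where $\frac12\e^{-1/2}\le n\le2\e^{-3/2}$ and $|n-N|\ge N/10$, the function $\e^3/p(n)$ agrees with a symbol. For $|n-N|\le1/\e$ we have $|p^{(j)}(n)|\le C\e^{3+j}$ for all $j$.
\end{lemma}

\begin{proof}
Write $e^{-2n\tau}p=\kappa_1-\kappa_2$, where
\[
\kappa_1(n)=\frac{(1-\mu^2)e^{-2n\e}}{1-\mu^2e^{-2n\e}},\qquad\kappa_2(n)=1-e^{-2n\tau}.
\]
For $0<n\le4\e^{-3/2}$ the function $\kappa_1$ decreases and $\kappa_2(n)=2n\tau(1+o(1))$. They agree at $N$, where they are comparable to $\e^3$. If $|n-N|\ge N/20$, one of them is therefore at least $1.04$ times the other, and
\[
|p|\ge c(\kappa_1+\kappa_2)\ge c\e^3 .
\]
Moreover $|\kappa_1^{(j)}|\le C\e^j\kappa_1$ and $|\kappa_2^{(j)}|\le C\tau^j$ for $j\ge1$, which gives the second assertion. Since $(n\e)^j\kappa_1(n)\lesssim\kappa_1(n)+\e^3$, we also get $n^j|p^{(j)}|\lesssim|p|$ for $|n-N|\ge N/20$. Multiplying $\e^3/p$ by cutoffs proves the first assertion.
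\end{proof}

\section{An asymptotic solution}

We now move the curve. For a real function $h\in\cO(\e^5)$ put
\[
\gamma_h=\gamma-ih\gamma',\qquad\cR(I,\psi,h)=R(I,\psi)\circ\gamma_h .
\]
Our aim is to make $\cR$ negligible while $F$ stays non-constant.

Let $\sigma=c_0\omega$ with a small constant $c_0>0$, and put $\Phi_0=\partial\Pi\sigma$. This function is bounded in $C^\infty$, and we choose $c_0$ so that $|\Phi_0|\le(1-|\mu|)/2$. Since $\sigma-2\Re\Pi\sigma$ is constant on $\Gamma$, the function $\Phi_0$ is purely imaginary off $\supp\sigma$. After transplanting to the unit circle, the derivative of $\Pi\sigma$ at a point $\zeta$ off the support has modulus $\frac1{2\pi}\int\sigma(\zeta')|\zeta-\zeta'|^{-2}|d\zeta'|$. Hence
\begin{equation}\label{beta}
\Phi_0=i\beta,\qquad\beta\text{ real},\quad|\beta|\ge c\qquad\text{for }0.15\le|x|\le\pi .
\end{equation}
For $\lambda\in[1,2]$ set
\[
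X=e^{-iNx},\qquad A=\lambda\alpha\rho,\qquad\Phi=\Phi_0+A(X+\mu\ol X).
\]
The function $\Phi$ will be the leading term of $\partial F$.

Write $y=(I,\psi,h)\in\cY(\e^b)$ if $I,\psi$ are holomorphic in $U$, $h$ is real, and
\[
\sup_U(|I|+|\psi|)\lesssim\e^{b-4},\qquad I,\,TI,\,\psi\in\cO(\e^{b+1}\rho),\qquad h\in\cO(\e^{b+4}).
\]
The model for the derivative of $\cR$ is
\[
L_0y=R(I,\psi)|_\Gamma-2ih\Phi .
\]
The next proposition is the heart of the construction. Section 3 cannot treat frequencies near $N$, where $p$ vanishes. It cannot treat frequencies near $0$ in the region where $\rho$ is large either, because the solution given by Proposition \ref{low} spreads over all of $\Gamma$. The function $h$ takes care of both.

\begin{proposition}\label{model}
For every $f\in\cO(\e^{b+4}\rho)$ there is $y\in\cY(\e^b)$ with $L_0y\equiv f$.
\end{proposition}

\begin{proof}
By linearity we may take $b=-4$, so that $f\in\cO(\rho)$. We subtract elements of $L_0\cY(\e^{-4})$ from $f$ in three steps.

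\medskip\noindent{\it Step 1: reduction to $f$ supported in $S$.}
We have $(1-\chi_1)f\in\cO(1)$. By Lemma \ref{proj} there is $\psi\in\cO(1)$, holomorphic and $\lesssim1$ in $U$, with $\Im\psi\equiv\Im(1-\chi_1)f$ on $\Gamma$. Then
\[
f-R(0,\psi)=f+\ol\psi\equiv\chi_1f+g
\]
with a real $g\in\cO(1)$. On the support of $1-\chi_1$ we have $-2i\Phi=2\beta$. So $h=(1-\chi_1)g/(2\beta)$ removes $(1-\chi_1)g$. What is left belongs to $\cO(\rho)$ and is supported in $S$. We call it $f$ again.

\medskip\noindent{\it Step 2: the frequencies near $0$ and $N$.}
Fix $\chi_0\in C^\infty(\R)$, equal to $1$ on $[-\frac1{10},\frac1{10}]$ and supported in $[-\frac15,\frac15]$. With $M(n)=\chi_0(n/N)$ put
\[
f_0=\tfrac i2M[f],\qquad f_1=\tfrac i2M[\ol Xf].
\]
These functions belong to $\cO(\rho)$ and are concentrated in $S$. We look for $h$ of the form
\[
h=2\Re(h_1X+h_2X^2).
\]
Then $h\Phi=\sum_{l=-3}^3g_lX^l$, where
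\[
g_0=A(\ol{h_1}+\mu h_1),\qquad g_1=\Phi_0h_1+\mu Ah_2 .
\]
On $\supp\chi$ we have $A=\lambda\rho$. On $\supp(1-\chi)$ we have $\rho=1$ and $|\Phi_0|\ge c$. Since $0<|\mu|<1$, we can define $h_*,h_1,h_2$ by
\[
\ol{h_*}+\mu h_*=\frac{\chi f_0}{A},\qquad
h_1=h_*+\frac{(1-\chi)f_1}{\Phi_0},\qquad
h_2=\frac{\chi f_1-\Phi_0h_*}{\mu A}.
\]
All three belong to $\cO(1)$, and so does $h$. We get $g_1=f_1$. The function $g_0-f_0$ is supported in $\supp(1-\chi)$, so it belongs to $\cO(1)$.

Each $g_l$ belongs to $\cO(\rho)$ and is concentrated in $S$. It is a combination of $f_0,f_1$ and their conjugates, with coefficients all of whose derivatives are $\lesssim\e^{-5}$. Up to a negligible function its spectrum therefore lies in $|n|\le N/4$. The new remainder is
\begin{equation}\label{rem}
f+2ih\Phi=\Big\{f-M[f]-XM[\ol Xf]+2i\sum_{l\ne0,1}g_lX^l\Big\}+2i(g_0-f_0).
\end{equation}
Up to a negligible function, the term in braces has no spectrum in $|n|\le N/10$ or in $|n-N|\le N/10$.

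\medskip\noindent{\it Step 3: the remaining frequencies.}
Apply the symbol $\chi_0(\e^{1/2}n/10)$ to the last term of \eqref{rem}. The result has $j$-th derivative $\lesssim\e^{-j/2}$, so it belongs to $\cS(1)$. We remove it by Proposition \ref{low}.

By Lemma \ref{mult}, what remains is $\equiv f_++\ol{f_-}$, where $f_\pm\in\cO(\rho)$ are waves and $f_+$ has no spectrum in $|n-N|\le N/10$. By Lemma \ref{symb}, $a=(1/p)[f_+]$ is a wave in $\cO(\e^{-3}\rho)$. By Proposition \ref{high}, the triple
\[
y=\big(\cH a,\ \cH(\mu\,m[a]-f_-),\ 0\big)
\]
belongs to $\cY(\e^{-4})$ and satisfies $L_0y\equiv f_++\ol{f_-}$.
\end{proof}

We next define the first approximation. All derivatives of $A$ are $\lesssim\rho$. So $iAX/N$ becomes a wave $a$ after we delete the negligible part of its Fourier series with $|n-N|>\e^{-1/2}$. Let $(I_0,\psi_0)$ be the sum of $(\cH a,\cH(\mu\,m[a]))$ and the pair given by Proposition \ref{low} for $f=\sigma$. Put $y_0=(I_0,\psi_0,0)$.

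Since $p(N)=0$, Lemma \ref{symb} shows that $p(N+n)=\e^4nM(n)$ for $|n|\le\e^{-1/2}$, with a symbol $M$. Hence $p[a]\equiv-\e^4N^{-1}XM[\partial A]\in\cO(\e^5\rho)$. Also $\sigma\in\cO(\e^5\rho)$ provided that $\omega=1$ on $\supp\sigma$. To ensure this, \emph{we take the cutoff in the definition of $\sigma$ at half scale}; that is, from now on
\[
\sigma(x)=c_0\,\omega(2x)\ \text{ for }|x|\le0.05,\qquad\sigma(x)=0\ \text{ for }0.05\le|x|\le\pi,
\]
and $\Phi_0$, $\Phi$, $y_0$ are formed with this $\sigma$. The proofs of \eqref{beta} and Proposition \ref{model} apply unchanged, since they use only that $\sigma$ is a small non-zero smooth function with $\sigma\ge0$ and support in $|x|\le0.1$. Now $\rho=\e^{-5}$ on $\supp\sigma$. Since $\partial a\equiv AX+iX\partial A/N$ and $m[a]=a-p[a]$, Propositions \ref{low} and \ref{high} give
\begin{equation}\label{start}
\cR(y_0)\in\cO(\e^5\rho),\qquad I_0,\,TI_0,\,\psi_0\in\cO(\rho),\qquad\partial(I_0+TI_0)-\Phi\in\cO(\e^{1/4}\rho).
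\end{equation}

\begin{proposition}\label{formal}
There is $y=(I,\psi,h)\in y_0+\cY(\e)$ such that
\begin{enumerate}
\item[(i)] $\cR(y)\equiv0$ and $\partial F-\Phi\in\cO(\e^{1/4}\rho)$;
\item[(ii)] for every $b$ and $f\in\cO(\e^{b+4}\rho)$ there is $\dot y\in\cY(\e^b)$ with $d\cR(y)\dot y\equiv f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g$ be holomorphic and moderate in the $\e^3/2$-neighbourhood of $\Gamma$, with $g\in\cO(B)$ on $\Gamma$, and let $h\in\cO(\e^5)$. Then
\begin{equation}\label{taylor}
g\circ\gamma_h-g\circ\gamma=\sum_{n\ge1}\frac{(-ih\gamma')^n}{n!}\,g^{(n)}\circ\gamma\ \in\ \cO(\e^4B).
\end{equation}
Indeed the $n$-th term belongs to $\cO(\e^{4n}B)$, and by Cauchy's estimates the tail starting at $n$ has $C^j$ norm $O(\e^{n-C_j})$, with $C_j$ independent of $n$.

Take any $y=(I,\psi,h)\in y_0+\cY(\e)$ and $\dot y=(\dot I,\dot\psi,\dot h)\in\cY(\e^b)$. By \eqref{start}, on $\Gamma$ we have
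\begin{equation}\label{apr}
I,\,TI,\,\psi\in\cO(\rho),\qquad\partial F-\Phi\in\cO(\e^{1/4}\rho),\qquad\partial R(I,\psi)\in\cO(\e\rho).
\end{equation}
By \eqref{nbhd} we can apply \eqref{taylor} to $\dot I,T\dot I,\dot\psi$ and to the complex derivatives of $I,TI,\psi$. This gives, with all functions on the right taken on $\Gamma$,
\[
d\cR(y)\dot y=R(\dot I,\dot\psi)-i\dot h\big(\partial F+\mu^{-1}\ol{\partial TI}+\ol{\partial\psi}\big)+\cO(\e^{b+5}\rho).
\]
The expression in parentheses equals $2\partial F-\partial R(I,\psi)$. So \eqref{apr} yields
\begin{equation}\label{close}
d\cR(y)\dot y-L_0\dot y\in\cO(\e^{b+4+1/4}\rho).
\end{equation}

Suppose that $y_n\in y_0+\cY(\e)$ satisfies $\cR(y_n)\in\cO(\e^{5+n/4}\rho)$, as $y_0$ does. By Proposition \ref{model} choose $\dot y\in\cY(\e^{1+n/4})$ with $L_0\dot y\equiv-\cR(y_n)$, and put $y_{n+1}=y_n+\dot y$. The estimate \eqref{close} is uniform on the segment from $y_n$ to $y_{n+1}$. Integrating it gives $\cR(y_{n+1})\in\cO(\e^{5+(n+1)/4}\rho)$. Asymptotic summation yields $y$ satisfying (i).

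For (ii), solve $L_0\dot y\equiv f$. By \eqref{close} the error $f-d\cR(y)\dot y$ gains a factor $\e^{1/4}$. Repeat and take an asymptotic sum.
\end{proof}

The parameter $\lambda$ serves to keep the critical points of $F$ off the curve.

\begin{lemma}\label{nonzero}
For small $\e$ one can choose $\lambda\in[1,2]$ so that $|F_z|\ge c\e^2$ on the curve $\gamma_h$.
\end{lemma}

\begin{proof}
By \eqref{taylor} applied to $F_z\in\cO(\rho)$, it suffices to arrange $|\partial F|\ge\e^2\rho$ on $\Gamma$. For $|x|\le0.2$ we have $|\Phi|\ge(1-|\mu|)\rho/2$, and for $0.3\le|x|\le\pi$ we have $|\Phi|=|\beta|\ge c$. In these regions the inequality holds for all $\lambda$. In the remaining region $\rho=1$ and, with $t=Nx$,
\[
\Phi=\lambda\alpha(1+\mu)\cos t+i\{\beta-\lambda\alpha(1-\mu)\sin t\}.
\]
Call $(t,\lambda)$ bad if $|\partial F|<\e^2$ there. At a bad point $|\Phi|\le\e^{1/5}$, so $\alpha\ge c$ and $|\cos t|\le C\e^{1/5}$. Thus the bad points lie in $O(N)$ rectangles
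\[
|t-\pi/2-l\pi|\le C\e^{1/5},\qquad1\le\lambda\le2,
\]
on each of which $\alpha\ge c$. On such a rectangle, by Proposition \ref{formal}(i), the Jacobian matrix of $(\Re\partial F,\Im\partial F)$ with respect to $(t,\lambda)$ is
\[
(-1)^{l+1}\alpha\begin{pmatrix}\lambda(1+\mu)&0\\0&1-\mu\end{pmatrix}+o(1).
\]
Its symmetric part is uniformly definite. Hence two bad points of the same rectangle are at distance at most $C\e^2$. The values of $\lambda$ which occur at bad points therefore form a set of measure $O(N\e^2)$, and this tends to $0$.
\end{proof}

\section{Proof of the key lemma}

Fix $\lambda=\lambda(\e)$ as in Lemma \ref{nonzero}, and let $y=(I,\psi,h)$ be given by Proposition \ref{formal}. Since $\|\gamma_h-\gamma\|_{C^2}\lesssim\e^3$, the curve $\gamma_h$ has curvature at least $c\e$. Let $Z_0$ be a conformal map of the unit disc onto its interior, with $Z_0(0)=z_*$.

The curves $\gamma_h$ are bounded in $C^4$. The Schauder estimates and Hopf's lemma for the Green function $\log|Z_0^{-1}|$ show that $Z_0$ is bounded in $C^3$ and that $|Z_0'|\ge c$. After magnification by $1/\e$ the curves are locally bounded in every $C^j$. The local Schauder estimates then give the bound $C\e^{1-j}$ for the $j$-th derivatives of $Z_0^{-1}$ and $Z_0$, $j\ge1$. Consequently the change of parameter defined by $\gamma_h(x)=Z_0(e^{i\theta})$, and its inverse, preserve each class $\cO(\e^b)$.

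On the unit circle let $H^s_{\ge0}$ and $H^s_{\ge1}$ be the closed subspaces of the Sobolev space $H^s$ spanned by $e^{in\theta}$ with $n\ge0$ and $n\ge1$, respectively. Let $P_+$ be the projection onto the modes $n\ge1$, and put $\langle f,g\rangle=\Re\int\bar fg\,d\theta$. For $J\in\cA$ and $Z\in H^3_{\ge0}$ with $\|Z-Z_0\|_{H^3}<\e^4$ define
\[
\cN(J,Z)=P_+\big[\{J+TJ-\mu^{-1}\ol{(J+TJ)}\}\circ Z\big]\in H^3_{\ge1}.
\]
If $Z$ is univalent on the closed disc, $\cN(J,Z)=0$ says exactly that $J+TJ$ is compatible with the image of $Z$. By \eqref{RF},
\begin{equation}\label{NR}
\cN(J,Z_0)=P_+[R(J,\dot\psi)\circ Z_0]\qquad\text{for all }J,\dot\psi\in\cA .
\end{equation}
In particular $\cN(I,Z_0)$ is negligible.

The map $\cN$ is real linear in $J$. Since $H^3$ is an algebra, \eqref{nbhd} and Cauchy's estimates show that $\cN$ is smooth, and that its first and second derivatives are moderate for $\|J-I\|_{\cA}\le1$. Its derivative at $(I,Z_0)$ is
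\[
L(\dot I,\dot Z)=\cN(\dot I,Z_0)+P_+\big[V\dot Z-\mu^{-1}\ol{V\dot Z}\big],\qquad V=F_z\circ Z_0 .
\]

\begin{lemma}\label{inverse}
For small $\e$ the operator $L:\cA\times H^3_{\ge0}\to H^3_{\ge1}$ has a right inverse of moderate norm.
\end{lemma}

\begin{proof}
We first prove this with $H^0$ in place of $H^3$. If it were false, there would be a sequence $\e\to0$ and functions $\varphi\in H^0_{\ge1}$ with $\|\varphi\|=1$ and $\|L^*\varphi\|=O(\e^\infty)$. We work along this sequence. In Steps 1--3, functions are measured in $L^2$. Put
\[
W=\partial_\theta(F\circ Z_0)=ie^{i\theta}Z_0'V,\qquad Q=\varphi\ol W .
\]
By Lemma \ref{nonzero}, $\|Q\|\ge c\e^2$.

\medskip\noindent{\it Step 1: $\Im Q=O(\e^\infty)$.}
We have
\[
\langle\varphi,L(0,\dot Z)\rangle=\Re\int(\ol\varphi-\mu^{-1}\varphi)V\dot Z\,d\theta .
\]
Hence $(1-P_+)[(\ol\varphi-\mu^{-1}\varphi)V]=O(\e^\infty)$. Multiplying by the bounded holomorphic function $ie^{i\theta}Z_0'$, we get
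\[
(1-P_+)[\ol\varphi W-\mu^{-1}\varphi W]=O(\e^\infty).
\]
By \eqref{RF} and $\cR(y)\equiv0$, we have $\ol W-\mu^{-1}W\equiv\partial_\theta\{(\psi-\mu^{-1}I)\circ Z_0\}$. The right side has only positive modes, so
\[
(1-P_+)[\varphi\ol W-\mu^{-1}\varphi W]=O(\e^\infty).
\]
Subtraction gives $(1-P_+)\Im Q=O(\e^\infty)$. Since $\Im Q$ is real valued, the claim follows.

\medskip\noindent{\it Step 2: $Q=Q_0+O(\e^\infty)$ with $Q_0\in\cO(\e^{-C})$.}
Fix $\eta>0$. Since $W\in\cO(\e^{-C})$, its modes with $|n|>\e^{-1-\eta}$ are negligible. Since $\varphi$ has only positive modes, the part of $Q$ with $n<-\e^{-1-\eta}$ is $O(\e^\infty)$. By Step 1 the same holds for the part with $n>\e^{-1-\eta}$. Both statements remain true if $\eta=\eta(\e)$ tends to $0$ slowly enough. Let $Q_0$ be the corresponding partial sum of the Fourier series of $Q$. It belongs to $\cO(\e^{-C})$ by Bernstein's inequality.

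\medskip\noindent{\it Step 3: the contradiction.}
By Proposition \ref{formal}(ii) there is a moderate $\dot y=(\dot I,\dot\psi,\dot h)$ with $d\cR(y)\dot y\equiv WQ_0$. The function $d\cR(y)\dot y$ is the sum of $R(\dot I,\dot\psi)\circ Z_0$ and the derivative of $R(I,\psi)$, at the points of $\gamma_h$, in the direction $-i\dot h\gamma'$. By \eqref{NR},
\[
\langle\varphi,R(\dot I,\dot\psi)\circ Z_0\rangle=\langle\varphi,L(\dot I,0)\rangle=O(\e^\infty).
\]
For the second term put $Y=\partial_\theta\{(\mu^{-1}TI+\psi)\circ Z_0\}$. The derivative of $R(I,\psi)$ in the direction $\partial_\theta Z_0$ is $W-\ol Y\equiv0$. Its derivative in the direction $i\partial_\theta Z_0$ is $iW+i\ol Y\equiv2iW$. So the second term equals $igW+O(\e^\infty)$, with a real moderate function $g$. By Step 1,
\[
\langle\varphi,igW\rangle=\int g\Im Q\,d\theta=O(\e^\infty).
\]
It follows that $\|Q_0\|^2=\langle Q,Q_0\rangle=\langle\varphi,WQ_0\rangle=O(\e^\infty)$. This contradicts $\|Q\|\ge c\e^2$.

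\medskip\noindent{\it Step 4: regularity.}
Let $f\in H^3_{\ge1}$, and let $(\dot I,\dot Z)$ be its image under the right inverse just obtained. Since $\dot Z$ has no negative modes, the coefficient of $e^{-in\theta}$ in $V\dot Z$ is at most $C(1+n)^{-4}\|V\|_{H^4}\|\dot Z\|_{L^2}$ for $n\ge0$. So $(1-P_+)[V\dot Z]$ and $P_+[\ol{V\dot Z}]$ are bounded in $H^3$ by $\e^{-C}\|f\|_{L^2}$. The equation $L(\dot I,\dot Z)=f$ then bounds $P_+[V\dot Z]$ in $H^3$ by $\e^{-C}\|f\|_{H^3}$. Finally $1/V$ is moderate in $H^3$ by Lemma \ref{nonzero}. Hence $\|\dot Z\|_{H^3}\le\e^{-C}\|f\|_{H^3}$.
\end{proof}

We can now finish the proof. Let $L^{-1}$ denote the right inverse. The value $\cN(I,Z_0)$ is $O(\e^\infty)$, while $L^{-1}$ and $d^2\cN$ are moderate. So for a large constant $C_1$ and small $\e$, the map
\[
f\longmapsto f-\cN\big((I,Z_0)+L^{-1}f\big)
\]
is a contraction of the ball $\|f\|_{H^3}\le\e^{C_1}$ in $H^3_{\ge1}$. Its fixed point gives $(I_1,Z_1)$ with
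\[
\cN(I_1,Z_1)=0,\qquad\|I_1-I\|_{\cA}+\|Z_1-Z_0\|_{H^3}=O(\e^\infty).
\]
Moreover $d\cN(I_1,Z_1)L^{-1}$ is close to the identity, so $d\cN(I_1,Z_1)$ is onto.

Since $H^3\subset C^2$, the pair $(J,Z)=(I_1,Z_1)$ has the following properties for small $\e$.
\begin{enumerate}
\item[(a)] $Z$ embeds the circle as a curve of positive curvature in the $\e^4$-neighbourhood of $\Gamma$. By the argument principle it maps the disc conformally onto a convex domain $D$, and $\ol{E_{-\e^2/4}}\subset D\subset\ol D\subset U$.
\item[(b)] $(J+TJ)_z\ne0$ on $\partial D$, and $d_H(\ol D,K)<\delta$.
\end{enumerate}
Also $\diam E<\delta$ and $d_H(\ol U,K)<\delta$. We now fix such an $\e$, and with it $E$ and $U$. Properties (a) and (b) hold for all $(J,Z)$ close to $(I_1,Z_1)$.

Let $\cV$ and $I_*$ be given. By (b) and the estimate in Step 4, the derivative of $\cN$ with respect to $Z$ at $(I_1,Z_1)$ is a Toeplitz operator with non-vanishing symbol plus a compact operator. Here the symbol $(I_1+TI_1)_z\circ Z_1$ is smooth, by the last paragraph of this section. So this derivative is Fredholm. Since $d\cN(I_1,Z_1)$ is onto and $\cV$ is dense, there is a finite-dimensional subspace $\cV_0\subset\cV$ such that $d\cN(I_1,Z_1)$ maps $\cV_0\times H^3_{\ge0}$ onto $H^3_{\ge1}$.

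By the implicit function theorem, for every $J_0$ close enough to $I_1$ there are a small $J_1\in\cV_0$ and $Z$ close to $Z_1$ with $\cN(J_0+J_1,Z)=0$. Choose $J_0\in tI_*+\cV$ with a small real $t\ne0$. Then $J=(J_0+J_1)/t$ belongs to $I_*+\cV$, and $\cN(J,Z)=0$. By (a) and (b), the function $F=J+TJ$ is holomorphic on $U\setminus D$, is not constant, and is compatible with $D$.

It remains to see that $Z$ is analytic across the circle whenever $\cN(J,Z)=0$ and (a), (b) hold. On the circle $(F-\mu\ol F)\circ Z=g$, with $g$ holomorphic in the disc. Hence $\ol{F\circ Z}=(F\circ Z-g)/\mu$ there. Thus $F\circ Z$ and its conjugate both extend holomorphically to an inner collar of the circle. By reflection $F\circ Z$ continues across the circle. Since $F_z\ne0$ on $\partial D$, so does $Z$. Therefore $\partial D$ is real analytic, and the key lemma is proved. \qed

\section{The linearized problem}

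\begin{proof}[Proof of Proposition \ref{born}]
The hypothesis says that $\int(\chi_{D_1}-\chi_{D_2})\ol{u_z}\,g\,dx=0$ for every complex polynomial $g$. The complement of $\ol{D_1}\cup\ol{D_2}$ is connected. By Runge's theorem we may therefore take for $g$ the product of $u_z$ with any function holomorphic near this set. Hence
\begin{equation}\label{bornid}
\int(\chi_{D_1}-\chi_{D_2})\,|u_z|^2H\,dx=0
\end{equation}
whenever $H$ is the real part of such a function.

Suppose $D_1\ne D_2$. We get a contradiction by finding an admissible $H$ which is positive on $D_1\setminus D_2$ and negative on $D_2\setminus D_1$. If the domains are nested, a constant works. If they are disjoint, an affine function works.

Otherwise place the origin in $D_1\cap D_2$. By dilation, \eqref{bornid} holds for every bounded harmonic function $H$ on the star-shaped domain $D_1\cup D_2$. The difference of the radial functions of $D_1$ and $D_2$ is analytic, so it changes sign in finitely many directions. Let $z_1,\dots,z_{2n}\in\partial D_1\cap\partial D_2$ be the corresponding points in counterclockwise order, with $z_{2n+1}=z_1$. Number them so that $D_1\setminus D_2$ lies in the sectors from $z_j$ to $z_{j+1}$ with $j$ odd.

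Both domains are strictly convex, so each meets the line through $z_j$ and $z_{j+1}$ exactly in the open chord. Therefore
\[
\theta_j(z)=\arg\frac{z_{j+1}-z}{z_j-z}\in(0,2\pi)
\]
is harmonic in $D_1\cup D_2$. The sum $\sum_j\theta_j$ is constant, and it equals $2\pi$ at the origin.

We have $\theta_j>\pi$ exactly to the right of the line directed from $z_j$ to $z_{j+1}$. The open arcs of $\partial D_1$ and $\partial D_2$ in the $j$-th sector lie on that side. A point of the symmetric difference in this sector is joined to one of these arcs by a radial segment within the symmetric difference, and such a segment does not meet the line. So $\theta_j>\pi$ at that point. Thus
\[
H=\sum_{j\ \mathrm{odd}}\theta_j-\pi=\pi-\sum_{j\ \mathrm{even}}\theta_j
\]
has the required signs.
\end{proof}

\end{document}
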